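\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\ii}{\mathrm{i}}

\title{The Error of Iterative Filtering Is Optimal\\ Unless Sparse Parities Are Easy}
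\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how accurately an efficient algorithm can estimate a high-dimensional Gaussian when an $\eps$-fraction of its input is corrupted. Iterative filtering has error $O(\eps\sqrt{\log(1/\eps)})$ for the mean and $O(\eps\log(1/\eps))$ for the covariance, while unrestricted estimators have error $O(\eps)$. We prove that no polynomial-time algorithm improves either bound by more than a constant factor, unless sparse parities with noise, and therefore juntas, can be learned by polynomial-size circuits whose exponent is independent of the sparsity. The lower bounds hold for constant $\eps$ and for any polynomial number of samples. They extend to robust sparse mean estimation and robust sparse PCA, and we also rule out error $O(\eps)$ for robust linear regression. All of them follow from one reduction, which hides every small smooth perturbation of the Gaussian that matches enough moments along a single random direction.
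\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Background}

Algorithmic robust statistics began with the problem of learning a Gaussian from data that has been tampered with~\cite{DKKLMS16,LRV16}. We work in its standard contamination model.

\begin{definition}\label{def:adv}
Let $0<\eps<1/2$. An \emph{$\eps$-corrupted sample} of size $N$ from a distribution $D$ is obtained by drawing $N$ independent points from $D$ and handing them to an adversary, who may overwrite any $\eps N$ or fewer of them.
\end{definition}

In this model, iterative filtering finds the mean of $\cN(\mu,I)$ to error $O(\eps\sqrt{\log(1/\eps)})$ and the covariance of $\cN(0,\Sigma)$ to relative error $O(\eps\log(1/\eps))$~\cite{DKKLMS16}. Diakonikolas, Karmalkar, Kane, Price and Stewart~\cite{DKKPS19} carried the method over to sparse problems, matching the accuracy of the convex programs of~\cite{BDLS17}. From $\mathrm{poly}(k,\log d,1/\eps)$ samples, their filters estimate a $k$-sparse mean to error $O(\eps\sqrt{\log(1/\eps)})$, and the $k$-sparse spike of $\cN(0,I+\rho vv^T)$ to error $O(\eps\log(1/\eps)/\rho)$.

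These guarantees are called near-optimal because estimators with unlimited running time avoid the logarithms. Whether a polynomial-time algorithm can avoid them is one of the first questions asked in the area; it is Question~1.2 of~\cite{DKS17}. That paper gave a negative answer for Statistical Query algorithms, and later work did so for other restricted classes. Here we give a negative answer for all algorithms, by a reduction from a classical problem in learning theory.

\subsection{Our Results and Techniques}

In the \emph{$(m,\beta)$-parity problem} there is an unknown set $S^*\subseteq[n]$ of size $m$. The learner receives independent pairs $(x,y)$, where $x$ is uniform in $\{\pm1\}^n$ and $y\in\{\pm1\}$ has conditional mean $\beta\prod_{j\in S^*}x_j$. It must output $S^*$ with probability at least $2/3$. All known algorithms take time $n^{\Omega(m)}$; see, e.g.,~\cite{Val15}. We assume only that the exponent is unbounded.

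\begin{hypothesis}\label{hyp}
For every $C$ there are constants $m\ge2$ and $\beta\in(0,1)$ such that the $(m,\beta)$-parity problem has no circuits of size $O(n^C)$.
\end{hypothesis}

If this fails, then by the reduction of Feldman, Gopalan, Khot and Ponnuswami~\cite{FGKP09}, all $m$-juntas can be learned from uniform examples by circuits of size $f(m)\,n^{O(1)}$. So our results also hold under the assumption that juntas cannot be learned in this way.

We say that a task is \emph{solvable in size $d^t$} if, for all sufficiently large $d$, some randomized circuit of size $d^t$ solves it with probability at least $2/3$. The circuit may depend arbitrarily on $\eps$, and it may read as many samples as its size permits.

\begin{theorem}[Robust Mean Estimation]\label{thm:mean}
Assume Hypothesis~\ref{hyp}. For all $t\ge1$ and $\gamma\in(0,1]$ there is $\kappa>0$ such that, for every sufficiently small constant $\eps>0$, the following task is not solvable in size $d^t$. Given an $\eps$-corrupted sample from $\cN(\mu,I)$, where $\mu\in\R^d$ is $\lceil d^\gamma\rceil$-sparse, output $\widehat\mu$ with
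\[\|\widehat\mu-\mu\|_2\le \kappa\,\eps\sqrt{\log(1/\eps)}.\]
\end{theorem}

\begin{theorem}[Robust Covariance Estimation and PCA]\label{thm:pca}
Assume Hypothesis~\ref{hyp}. For all $t\ge1$ and $\gamma\in(0,1]$ there is $\kappa>0$ such that, for every sufficiently small constant $\eps>0$, neither of the following tasks is solvable in size $d^t$. Here $\rho=\kappa\,\eps\log(1/\eps)$, and $v\in\R^d$ is an unknown $\lceil d^\gamma\rceil$-sparse unit vector.
\begin{enumerate}
\item[(i)] Given an $\eps$-corrupted sample from $\cN(0,\Sigma)$, where $\Sigma=I$ or $\Sigma=I+\rho vv^T$, output $\widehat\Sigma$ with $\|\widehat\Sigma-\Sigma\|_2\le\rho/3$.
\item[(ii)] Given an $\eps$-corrupted sample from $\cN(0,I+\rho vv^T)$, output a unit vector $\widehat v$ with $(\widehat v\cdot v)^2\ge1/100$.
\end{enumerate}
\end{theorem}

The case $\gamma=1$ is the dense problem. The theorems match the upper bounds above up to constant factors. In particular, they exclude errors $o(\eps\sqrt{\log(1/\eps)})$ and $o(\eps\log(1/\eps))$ in time $f(\eps)\,d^{O(1)}$, for any function $f$. For sparse PCA, they show that the spike strength at which the filter of~\cite{DKKPS19} starts to work is optimal. A superpolynomial lower bound for the mean at fixed $\eps$ would be false, since error $O(\eps)$ is achievable in time $O_\eps(d^{O(\sqrt{\log(1/\eps)})})$~\cite{DKS17}.

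The reduction also applies to supervised problems. For regression with Gaussian covariates, error $O(\eps\log(1/\eps))$ is achievable in polynomial time~\cite{DKS19}, and Bakshi and Prasad~\cite{BP21} asked whether the logarithm can be removed. It cannot be removed entirely.

\begin{theorem}[Robust Linear Regression]\label{thm:reg}
Assume Hypothesis~\ref{hyp}. For all $t\ge1$ there is $\kappa>0$ such that, for every sufficiently small constant $\eps>0$, the following task is not solvable in size $d^t$. Given an $\eps$-corrupted sample of pairs $(x,y)$, where $x\sim\cN(0,I_d)$ and $y\mid x\sim\cN(w\cdot x,1)$, estimate $w$ to $\ell_2$-error $\kappa\,\eps\sqrt{\log(1/\eps)}$.
\end{theorem}

These results follow from a general theorem about non-Gaussian component analysis. Let $\phi_d$ be the standard Gaussian density on $\R^d$, and let $Z\sim\cN(0,1)$. If $a(z)=\int e^{\ii\omega z}\,d\alpha(\omega)$ for a complex measure $\alpha$ on $\R$, put $\|a\|_K=\int e^{K|\omega|}\,d|\alpha|(\omega)$. Call a real function $a$ \emph{$(M,K)$-admissible} if
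\[\|a\|_K\le e^{-K}\qquad\text{and}\qquad \E[a(Z)Z^j]=0\quad\text{for }0\le j<M.\]

\begin{theorem}[Moment Matching Implies Hardness]\label{thm:ngca-informal}
Assume Hypothesis~\ref{hyp}. For every $t\ge1$ there are $M$ and $K$ such that the following holds for every $(M,K)$-admissible $a$. Let $v$ be a uniformly random unit vector. No family of circuits of size $d^t$ distinguishes, with advantage $1/10$ for all large $d$, between samples with density $(1+a(v\cdot x))\phi_d(x)$ and samples from $\cN(0,I)$.
\end{theorem}

For example, let $A$ be any finite mixture of univariate Gaussians with variances in $(0,1)$ that matches $M$ moments of $\cN(0,1)$. The theorem then hides $(1-\eta)\cN(0,1)+\eta A$, for a constant $\eta>0$ depending on $A$ and $K$.

The proof has two parts. A hybrid argument with decoys shows that a large family of \emph{overlapping} parities, arranged along a tree, is jointly pseudorandom. An algebraic identity then produces one distribution with two descriptions, in two orthonormal bases. The first description shows that it looks Gaussian. The second shows that it looks like the distribution in Theorem~\ref{thm:ngca-informal}.

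\subsection{Related Work}

The closest earlier work is that of Diakonikolas, Kane and Stewart~\cite{DKS17}. They introduced the method of hiding a moment-matching distribution in a random direction, and used it to prove Statistical Query versions of Theorems~\ref{thm:mean} and~\ref{thm:pca}(i). Our univariate distributions follow their idea of repairing moments at distance about $\sqrt{\log(1/\eps)}$ from the origin. Their method has since been extended to low-degree tests~\cite{BBHLS21} and to sum-of-squares programs~\cite{DKPP24}. These lower bounds are unconditional, but each covers only one class of algorithms.

Reductions are known for other barriers in robust estimation. Hopkins and Li~\cite{HL19} connected estimation under resilience or bounded moments to small-set expansion; their inliers are not Gaussian. Brennan and Bresler~\cite{BB20} showed that a variant of the planted clique conjecture forces about $k^2$ samples for robust sparse mean estimation. Their result concerns the sample complexity of the algorithm of~\cite{DKKPS19}, and ours concerns its error.

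Continuous LWE gives cryptographic hardness for hidden directions with rapidly oscillating densities~\cite{BRST21,GVV22}. Klivans and Kothari~\cite{KK14} embedded sparse parities in Gaussian space to prove that halfspaces are hard to learn agnostically, and the way we turn bits into Gaussian coordinates is a variant of theirs. Sparse learning problems have also been shown hard under LWE~\cite{GVV22,Var26}. Those reductions need growing sparsity, so they do not give Hypothesis~\ref{hyp}.

\subsection{Paper Organization}

Section~\ref{sec:overview} outlines the reduction, and Section~\ref{sec:prelims} fixes the model. Section~\ref{sec:ngca} proves Theorem~\ref{thm:ngca-informal}. Section~\ref{sec:robust} derives the three lower bounds for robust estimation. Two lemmas are proved in the appendix.

\section{The Reduction}\label{sec:overview}

This section gives intuition only.

\paragraph{Why one parity is not enough.}
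From a noisy parity one can produce the density $(1+\beta\prod_{c=1}^m h_c(x_c))\phi_d(x)$, where the $x_c$ are the projections of $x$ on hidden orthogonal subspaces $V_c$ and the $h_c$ have mean zero. We call such a product a \emph{link} between the subspaces. On each $V_c^\perp$ this distribution is exactly standard Gaussian. Every vector $\mu$ has a large projection on some $V_c^\perp$, so the distribution cannot be $\eps$-close to $\cN(\mu,I)$ when $\|\mu\|_2\gg\eps$. It is natural to add more links on the same directions. But the obvious hybrid argument then fails, because simulating the other links requires the secret of the link being removed.

\paragraph{Decoys.}
Suppose that each of $m$ hidden structures is already known to be undetectable, and we want to link them. We first plant $n-1$ further copies of each structure, which is again undetectable. Even someone who knows where all the copies are does not know which $m$ of them are linked. That choice is a fresh parity secret, so the link can be removed. Recursing gives links at every node of an $m$-ary tree of height $q$, with one hidden direction at each leaf. Among these $m^q$ directions, a set that supports no link has size at most $(m-1)^q$. This is an arbitrarily small fraction when $q$ is large.

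\paragraph{Two bases.}
Add one more direction $v$, with coordinate $x_0=v\cdot x$, and split the resulting space into $m$ orthogonal subspaces $V_c$ in general position. We construct a function $g$ with
\[
\text{a combination of links between }V_1,\dots,V_m\;=\;g\;=\;a(x_0)+\text{terms built from links of the tree}.
\]
By the left side, the planted density $1+g$ looks Gaussian. By the right side, it looks like $1+a(x_0)$, even to someone who knows $v$. Such a $g$ exists because the codimension of $V_c^\perp$ exceeds the size of every link-free set. As a result, on $V_c^\perp$ the coordinate $x_0$ satisfies a monic polynomial equation whose coefficients are built from links. This is the mechanism behind Hilbert's theorem on the null cone. We use trigonometric polynomials so that all functions stay bounded, which is what allows $\eps$ to be constant.

\section{Preliminaries}\label{sec:prelims}

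\paragraph{Basic Notation}
For a function $f$ on a Euclidean space, $\E f$ is its standard Gaussian mean. A \emph{relative density} on a Euclidean space $V$ is a bounded function $p\ge0$ with $\E p=1$. A \emph{frame} is an isometric linear map $U:V\to\R^d$. To \emph{plant} relative densities $p_1,p_2,\dots$ on mutually orthogonal frames $U_1,U_2,\dots$ is to draw a point with density $\phi_d(x)\prod_j p_j(U_j^Tx)$. \emph{Random frames} are disjoint blocks of columns of one Haar-random orthogonal matrix. Conditioned on some of them, the others are random frames in the orthogonal complement. We write $\sG_d$ for the law of $N$ independent samples from $\cN(0,I_d)$, and $\He_j$ for the monic Hermite polynomial of degree $j$.

In Sections~\ref{sec:prelims} and~\ref{sec:ngca}, $m$ and $\beta$ are fixed. Multiplicative constants may depend on them, but exponents written $O(1)$ are absolute.

\paragraph{The Parity Test}
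Let $\sP_0$ be the law of $N$ independent uniform arrays $b\in\{\pm1\}^{m\times n}$. Let $\sP_1$ be obtained by drawing $s\in[n]^m$ uniformly, and then $N$ independent arrays with density $1+\beta\prod_{c=1}^m b_{c,s_c}$ relative to the uniform distribution. The following standard lemma is proved in Appendix~\ref{app:search}.

\begin{lemma}\label{lem:search}
If a circuit of size $T\ge N$ distinguishes $\sP_0$ from $\sP_1$ with advantage $\zeta$, then the $(m,\beta)$-parity problem on $n$ variables has a circuit of size $O((nT/\zeta)^{O(1)})$.
\end{lemma}

\paragraph{Simulators}
Circuits are Boolean and read real numbers in binary, so a circuit of size $T$ sees at most $T$ digits of each coordinate after the binary point. We describe our reductions over the reals and round them at the end.

A \emph{simulator} takes $N$ arrays and outputs $N$ points of $\R^d$, using $O(Nd^3)$ real operations in expectation. It may draw Gaussian vectors and random frames, and apply these frames to vectors. It may rejection-sample from relative densities that are trigonometric polynomials with $O(1)$ terms, in $O(1)$ variables, bounded by $O(1)$. It may also use \emph{advice}: a list of real parameters, such as coefficients and frequencies, each of expected magnitude $O(1)$, drawn independently of the input. In all our simulators, each output point has density at most $2^{O(d)}\phi_d$.

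We write $\sX\approx\sY$ if there is a chain $\sX=\sX_0,\dots,\sX_L=\sY$ with $L=O(n)$ in which every two consecutive laws are, in some order, the outputs of one simulator on $\sP_0$ and on $\sP_1$.

\begin{lemma}\label{lem:chain}
There is an absolute constant $C_0$ with the following property. If $\sX\approx\sY$ and a circuit of size $T\ge\max(n,d,N)$ distinguishes $\sX$ from $\sY$ with advantage $1/10$, then the $(m,\beta)$-parity problem on $n$ variables has a circuit of size $O(T^{C_0})$.
\end{lemma}

\begin{proof}
The circuit distinguishes some consecutive pair in the chain with advantage $\Omega(1/n)$. Consider the simulator for that pair. Except with probability $2^{-T}$, its advice and Gaussian draws have magnitude $2^{O(T)}$, and the Gaussian matrices orthonormalized to make its frames have least singular value at least $2^{-O(T)}$. With the same probability each rejection loop stops within $O(T)$ trials, and every acceptance test and output coordinate is at distance at least $2^{-O(T)}$ from a point where a relevant bit changes. So an execution with $O(T^{O(1)})$ bits of precision gives the circuit the same input bits, except with probability $O(2^{-T})$. Fix the rounded advice by averaging, and apply Lemma~\ref{lem:search}.
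\end{proof}

\section{Hiding a Moment-Matching Distribution}\label{sec:ngca}

We prove a slightly stronger form of Theorem~\ref{thm:ngca-informal}, in which the function may change from sample to sample. For $\mathbf a=(a_1,\dots,a_N)$, let $\sH_d(\mathbf a)$ be the following law: draw a uniform unit vector $v$, and then independent points, the $i$-th with density $(1+a_i(v\cdot x))\phi_d(x)$.

\begin{theorem}\label{thm:ngca}
For all $m\ge2$ and $\beta\in(0,1)$ there are integers $M,K,B$ such that $\sH_d(\mathbf a)\approx\sG_d$ whenever $d\ge Bn$ and $a_1,\dots,a_N$ are $(M,K)$-admissible. The implied constants depend only on $m$ and $\beta$.
\end{theorem}

Theorem~\ref{thm:ngca-informal} follows. Given $t$, take $m,\beta$ from Hypothesis~\ref{hyp} with $C=C_0t$, and apply Lemma~\ref{lem:chain} with $d=Bn$ and $T=d^t$. The same argument covers sequences $\mathbf a$ that depend on $d$.

\subsection{Trees of Parities}

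Let $\cT$ be a complete $m$-ary tree whose leaves carry Euclidean spaces, and let $V_\cT$ be their orthogonal sum. The height and the dimensions are constants. If the height is positive, let $\cT_1,\dots,\cT_m$ be the subtrees at the children of the root, and write $x\in V_\cT$ as $(x_1,\dots,x_m)$ accordingly.

\begin{definition}\label{def:pattern}
The only \emph{pattern} on a tree of height zero is the constant $1$. A pattern on a tree $\cT$ of positive height is a relative density on $V_\cT$ given in one of two forms:
\begin{itemize}
\item a \emph{product} $\prod_{c=1}^m p_c(x_c)$, where each $p_c$ is a pattern on $\cT_c$;
\item a \emph{link} $1+\beta\prod_{c=1}^m h_c(x_c)$, where $h_c:V_{\cT_c}\to[-1,1]$ and $\E h_c=0$.
\end{itemize}
\end{definition}

The constant $1$ is a pattern on every tree. The functions $h_c$ that we use are trigonometric polynomials with $O(1)$ terms, so simulators can sample from them.

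For a sequence $\mathbf p=(p_1,\dots,p_N)$ of patterns on $\cT$, let $\sX_d(\mathbf p,J)$ be the following law. Draw $J$ random frames $V_\cT\to\R^d$. Then, independently for each $i$, obtain the $i$-th point by planting $p_i$ on all $J$ frames. We say that this law has $J$ \emph{copies} of $\mathbf p$.

\begin{proposition}\label{prop:decoy}
For every tree $\cT$ and constant $L\ge1$ there is a constant $B(\cT,L)$ such that $\sX_d(\mathbf p,J)\approx\sG_d$ whenever $J\le Ln$ and $d\ge B(\cT,L)\,n$. The length of the chain and the order within each pair do not depend on $\mathbf p$, and the simulators use $\mathbf p$ only as advice.
\end{proposition}

By the last sentence, the proposition also applies when $\mathbf p$ is random and independent of the frames.

\begin{algorithm}[t]
\begin{algorithmic}[1]
\Procedure{Remove-Link}{$j$; $b^{(1)},\dots,b^{(N)}$}
\State Draw mutually orthogonal random frames $U_{j'}:V_\cT\to\R^d$ for $j'\in[J]\setminus\{j\}$, and $W_{c,l}:V_{\cT_c}\to\R^d$ for $c\in[m]$, $l\in[n]$.
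\For{$i=1,\dots,N$}
\State Assign $\prod_c p_{i,c}$ to $U_{j'}$ for $j'<j$, and assign $p_i$ to $U_{j'}$ for $j'>j$.
\If{$p_i$ is a product} assign $p_{i,c}$ to every $W_{c,l}$.
\Else{} assign $1+b^{(i)}_{c,l}\,h_{i,c}$ to every $W_{c,l}$.
\EndIf
\State Output a point obtained by planting the assigned relative densities.
\EndFor
\EndProcedure
\end{algorithmic}
\caption{The simulator that unlinks the $j$-th copy}\label{alg:link}
\end{algorithm}

\begin{proof}
We use induction on the height, for all $L$ at once. At height zero the two laws are equal. Otherwise, if $p_i$ is a product, let $p_{i,1},\dots,p_{i,m}$ be its factors. If $p_i=1+\beta\prod_c h_{i,c}$ is a link, put $p_{i,c}=1$. Let $\mathbf p^c=(p_{1,c},\dots,p_{N,c})$, which is a sequence of patterns on $\cT_c$. Set
\[B(\cT,L)=\max_c B(\cT_c,L+1)+(L+1)\dim V_\cT.\]

The induction hypothesis can be used in the presence of other planted copies, provided that they occupy at most $(L+1)n\dim V_\cT$ dimensions. Indeed, a simulator can draw the frames of those copies, sample the components along them, and place the output of the inductive simulator in the orthogonal complement. That complement has dimension at least $B(\cT_c,L+1)\,n$. We now pass from $\sX_d(\mathbf p,J)$ to $\sG_d$ in three stages.

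\emph{Adding decoys.} For $c=1,\dots,m$ in turn, use the induction hypothesis to add $n-1$ copies of $\mathbf p^c$.

\emph{Removing links.} To \emph{unlink} a copy of $\mathbf p$ is to replace $p_i$ by $\prod_cp_{i,c}$ on its frame, for every $i$. Let $\sY_j$ be the law in which the decoys are present and the first $j$ copies are unlinked. We claim that Algorithm~\ref{alg:link} outputs $\sY_{j-1}$ on $\sP_1$ and $\sY_j$ on $\sP_0$.

Fix $s\in[n]^m$. Regard $(W_{1,s_1},\dots,W_{m,s_m})$ as the frame of the $j$-th copy, and the other $W_{c,l}$ as the frames of the decoys. By Haar invariance, these frames have the correct joint law. If $p_i$ is a product, the $i$-th point has the law that both $\sY_{j-1}$ and $\sY_j$ require. If $p_i$ is a link, write $x_{c,l}=W_{c,l}^Tx$. For a uniform array $b$,
\[
\E_b\Big[\Big(1+\beta\prod_c b_{c,s_c}\Big)\prod_{c,l}\big(1+b_{c,l}\,h_{i,c}(x_{c,l})\big)\Big]=1+\beta\prod_c h_{i,c}(x_{c,s_c}),
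\]
and the expectation without the first factor equals $1$. So under $\sP_1$ with secret $s$, the $j$-th copy carries $p_i$, and under $\sP_0$ it carries $1$. In both cases the decoys carry $p_{i,c}=1$. Given $s$ and the frames, the points are independent. This proves the claim.

\emph{Removing what is left.} The law $\sY_J$ consists of $J+n-1\le(L+1)n$ copies of each $\mathbf p^c$. Remove them for $c=1,\dots,m$ in turn by the induction hypothesis.

The whole chain consists of $2m$ inductive chains and $J$ further steps, so its length is $O(n)$.
\end{proof}

All $J$ copies share one set of decoys. This is why the length of the chain is linear in $n$ at every height, and hence why $C_0$ does not depend on the tree.

Now let $\cT$ have height $q$ and leaves $1,\dots,\ell$, where $\ell=m^q$, and let each leaf carry $\R$. A \emph{fork} is a set of $m$ leaves, one below each child of some internal node. A set of leaves that contains no fork misses one of the subtrees $\cT_c$. By induction,
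\begin{equation}\label{eq:forkfree}
\text{a set of leaves that contains no fork has at most $(m-1)^q$ elements.}
\end{equation}
A \emph{fork function} is a function $\prod_{j\in S}h_j(x_j)$ on $\R^\ell$, where $S$ is a nonempty union of forks, $h_j:\R\to[-1,1]$, and $\E h_j=0$.

\begin{lemma}\label{lem:fork}
If $F$ is an integral of fork functions against a real signed measure of total variation at most $\beta^\ell$, then $1+F$ is a mixture of patterns on $\cT$.
\end{lemma}

\begin{proof}
By convexity, it suffices to treat $1+\lambda f$, where $f$ is a fork function on a set $S$ and $|\lambda|\le\beta^{|S|}$. We use induction on the height. Let $S_c$ be the part of $S$ in $\cT_c$, let $I=\{c:S_c\neq\emptyset\}$, and factor $f=\prod_{c\in I}f_c$ accordingly.

If $I=[m]$, then $1+\lambda f$ is a link, after absorbing $\lambda/\beta$ into $f_1$. Otherwise no fork in $S$ comes from the root, so each $f_c$ is a fork function on $\cT_c$. Write $\lambda=\prod_{c\in I}\lambda_c$ with $|\lambda_c|\le\beta^{|S_c|}$. Let $\sigma\in\{\pm1\}^I$ be uniform subject to $\prod_c\sigma_c=1$. Then
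\[1+\lambda f=\E_\sigma\prod_{c\in I}(1+\sigma_c\lambda_cf_c).\]
Each factor is a mixture of patterns by induction, so the right side is a mixture of products.
\end{proof}

\subsection{A Trigonometric Identity}

Put $r=(m-1)^q+1$, and fix $q$ so large that $mr\le\ell+1$. We index the coordinates of $\R^{\ell+1}$ by $0,1,\dots,\ell$. Coordinate $0$ is not a leaf of the tree.

\begin{proposition}\label{prop:identity}
There are positive integers $M$ and $Q$, an orthogonal decomposition $\R^{\ell+1}=V_1\oplus\dots\oplus V_m$, and a function
\begin{equation}\label{eq:G}
G(z)=(e^{\ii z_0}-1)^M+\sum_{\tau}\lambda_\tau\,e^{\ii l_\tau z_0}\prod_{j\in S_\tau}\big(\cos(z_j/Q)-1\big)^{e_{\tau j}}
\end{equation}
that vanishes on every $V_c^\perp$. Here the sum is finite, $\lambda_\tau\in\CC$, the numbers $l_\tau\ge0$ and $e_{\tau j}\ge1$ are integers, and each $S_\tau$ is a nonempty union of forks.
\end{proposition}

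We use three facts from commutative algebra.

\begin{fact}[see {\cite[Chapter 5]{AM69}}]\label{fact:algebra}
(a) An element of a field is integral over a subring if it lies in every valuation ring of the field that contains the subring. (b) In an integral extension, every maximal ideal of the smaller ring is the contraction of a maximal ideal of the larger ring. (c) In a finitely generated $\CC$-algebra, an element that lies in every maximal ideal containing a given ideal has a power in that ideal.
\end{fact}

\begin{proof}[Proof of Proposition~\ref{prop:identity}]
There is a rational orthogonal matrix of order $\ell+1$ whose square minors are all nonzero. Indeed, each minor is an analytic function on the connected group $SO(\ell+1)$, it is nonzero at some signed permutation matrix, and the rational points are dense by the Cayley transform. Split the columns of this matrix into $m$ groups of size at least $r$, and let $V_c$ be the span of the $c$-th group.

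The projection of $V_c$ to any $r$ coordinates is onto. Clearing finitely many denominators gives a positive integer $Q$ with the following property:
\begin{equation}\label{eq:generic}
\begin{gathered}
\text{for all $c$, all $I\subseteq\{0,\dots,\ell\}$ with $|I|<r$, and all $j\notin I$,}\\
\text{some integer vector $u\in V_c$ has $u_j=Q$ and vanishes on $I$.}
\end{gathered}
\end{equation}

Fix $c$ and let $\Lambda=V_c\cap\Z^{\ell+1}$. Let
\[\mathcal R=\CC[X_0^{\pm1},\dots,X_\ell^{\pm1}]\big/(X^u-1:u\in\Lambda).\]
This is the group algebra of $\Z^{\ell+1}/\Lambda$. That group is torsion-free, so $\mathcal R$ is a domain. For each fork $F$ put
\[y_F=\prod_{j\in F}(X_j+X_j^{-1}-2),\]
and let $\mathcal A\subseteq\mathcal R$ be the $\CC$-algebra generated by these elements.

We first show that $\mathcal R$ is integral over $\mathcal A$. Let $\operatorname{val}$ be a valuation of the fraction field of $\mathcal R$ that is nonnegative on $\mathcal A$. It vanishes on nonzero constants. Let $D=\{j:\operatorname{val}(X_j)\ne0\}$, and suppose that $D$ contains an index $j$.

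If $|D|\le r$, take $u$ from~\eqref{eq:generic} with $I=D\setminus\{j\}$. The relation $X^u=1$ gives $Q\operatorname{val}(X_j)=0$, a contradiction. If $|D|>r$, then $D$ contains at least $r$ leaves, and so it contains a fork $F$ by~\eqref{eq:forkfree}. For $j'\in F$ we have $\operatorname{val}(X_{j'}+X_{j'}^{-1}-2)=-|\operatorname{val}(X_{j'})|<0$. Hence $\operatorname{val}(y_F)<0$, again a contradiction. So $D$ is empty. By Fact~\ref{fact:algebra}(a), every $X_j^{\pm1}$ is integral over $\mathcal A$.

Next let $Y=X_0^Q$ and $\mathcal B=\mathcal A[Y]$. Consider a maximal ideal of $\mathcal B$ that contains every $y_F$. By Fact~\ref{fact:algebra}(b), it consists of the elements that vanish at some point $\chi\in(\CC\setminus\{0\})^{\ell+1}$ with $\chi^u=1$ for all $u\in\Lambda$. Now $\chi_j+\chi_j^{-1}-2=0$ only when $\chi_j=1$. So the set $I=\{j\ge1:\chi_j\ne1\}$ contains no fork, and $|I|<r$ by~\eqref{eq:forkfree}. Applying~\eqref{eq:generic} with $j=0$ gives $\chi_0^Q=1$. Thus the maximal ideal contains $Y-1$.

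By Fact~\ref{fact:algebra}(c), there are $M_c\ge1$ and polynomials $P_{c,F}$, in $Y$ and $y=(y_F)_F$, such that
\[(Y-1)^{M_c}+\sum_F y_F\,P_{c,F}(Y,y)=0\quad\text{in }\mathcal R.\]
Let $G_c(z)$ be the left side evaluated at $X_j=e^{\ii z_j/Q}$. If $z\perp V_c$, then $X^u=1$ for all $u\in\Lambda$, so $G_c(z)=0$. The product $G=\prod_cG_c$ has the form~\eqref{eq:G}, with $M=\sum_cM_c$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ngca}}

We turn vanishing on subspaces into vanishing of Gaussian marginals by running the heat equation backwards. For a trigonometric polynomial $F(z)=\sum_\omega\lambda_\omega e^{\ii\omega\cdot z}$, with arbitrary real frequencies, put
\[F^\sharp(x)=\sum_\omega\lambda_\omega\,e^{\|\omega\|^2/2}e^{\ii\omega\cdot x}.\]
This operation is linear, and it is multiplicative on functions of disjoint sets of coordinates. Let $\E_V$ denote Gaussian averaging over the component in a subspace $V$. Checking each exponential separately shows that
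\begin{equation}\label{eq:sharp}
\E_V F^\sharp=\big(F|_{V^\perp}\big)^\sharp,\qquad\text{and in particular}\qquad \E F^\sharp=F(0).
\end{equation}

For $\xi\in\R$ and $\theta\in[0,1]$, define the univariate function
\[a_{\xi,\theta}=\big(e^{\ii\xi z}(e^{\ii\theta z}-1)^M\big)^\sharp.\]
The next lemma says that these functions generate all admissible ones. It is a dual form of Whitney's theorem on polynomial approximation, and is proved in Appendix~\ref{app:whitney}.

\begin{lemma}\label{lem:atoms}
Let $C\ge M$. Suppose that $\|a\|_{C+1}<\infty$ and $\E[a(Z)Z^j]=0$ for $0\le j<M$. Then there is a complex measure $\nu$ on $\R\times[0,1]$ such that
\[a=\int a_{\xi,\theta}\,d\nu(\xi,\theta)\qquad\text{and}\qquad\int e^{\xi^2/2+C|\xi|}\,d|\nu|=O_{M,C}(\|a\|_{C+1}).\]
\end{lemma}

Let $\cT'$ be the tree of height one whose leaves carry $V_1,\dots,V_m$. The following lemma gives the distribution with two descriptions.

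\begin{lemma}\label{lem:two}
There is a constant $K$ such that, for every $(M,K)$-admissible $a$, some real function $g$ on $\R^{\ell+1}$ has the following properties.
\begin{enumerate}
\item[(i)] $1+g$ is a mixture of patterns on $\cT'$.
\item[(ii)] For each $x_0\in\R$, the function $(1+g(x_0,\cdot))/(1+a(x_0))$ is a mixture of patterns on $\cT$.
\end{enumerate}
The patterns are trigonometric polynomials with $O(1)$ terms, and their parameters have expected magnitude $O(1)$.
\end{lemma}

\begin{proof}
Let $C\ge M$ bound the norms of the frequencies in~\eqref{eq:G}, and put $\varpi(\xi)=e^{\xi^2/2+C|\xi|}$. Take $K\ge C+2$. Lemma~\ref{lem:atoms}, applied with $C+1$, gives $\nu$ with
\begin{equation}\label{eq:weight}
a=\int a_{\xi,\theta}\,d\nu\qquad\text{and}\qquad \int e^{|\xi|}\varpi(\xi)\,d|\nu|=O(e^{-K}).
\end{equation}
The implied constants in this proof do not depend on $K$. Define
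\[g_{\xi,\theta}=\big(e^{\ii\xi z_0}\,G(\theta z)\big)^\sharp\qquad\text{and}\qquad g=\operatorname{Re}\int g_{\xi,\theta}\,d\nu.\]
The function $g_{\xi,\theta}$ has $O(1)$ terms. Their frequencies have norm at most $|\xi|+C$, so their coefficients are $O(\varpi(\xi))$.

\emph{Proof of (i).} The function $e^{\ii\xi z_0}G(\theta z)$ vanishes on each $V_c^\perp$. By~\eqref{eq:sharp}, $\E_{V_c}g_{\xi,\theta}=0$ for all $c$. So $g_{\xi,\theta}$ is fixed by the operator $\prod_c(1-\E_{V_c})$. This operator maps $e^{\ii\omega\cdot x}$ to
\[\prod_{c=1}^m\Big(e^{\ii\omega_c\cdot x}-e^{-\|\omega_c\|^2/2}\Big),\]
where $\omega_c$ is the projection of $\omega$ on $V_c$. The real and imaginary parts of the $c$-th factor are functions on $V_c$ with mean zero and magnitude at most $2$. After expanding, $g$ is therefore an integral of products $\prod_ch_c$ as in Definition~\ref{def:pattern}, against a real signed measure. By~\eqref{eq:weight}, its total variation is $O(e^{-K})$. For large $K$ this is at most $\beta$, and then $1+g$ is a mixture of links and the constant $1$. The factor $e^{|\xi|}$ in~\eqref{eq:weight} shows that the frequencies have expected norm $O(1)$.

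\emph{Proof of (ii).} By~\eqref{eq:G} and multiplicativity,
\[
g_{\xi,\theta}(x)=a_{\xi,\theta}(x_0)+\sum_\tau\lambda_\tau\,\big(e^{\ii(\xi+l_\tau\theta)z}\big)^\sharp(x_0)\prod_{j\in S_\tau}\big((\cos(\theta z/Q)-1)^{e_{\tau j}}\big)^\sharp(x_j).
\]
In each summand, the factor in $x_0$ has magnitude $O(\varpi(\xi))$. The factor in $x_j$ is real and bounded by $O(1)$, and it has mean zero by~\eqref{eq:sharp}. So for each $x_0$, the function $g(x_0,\cdot)-a(x_0)$ is an integral of fork functions against a real signed measure of total variation $O(e^{-K})$. Since $|a|\le e^{-K}\le1/2$, the same is true after division by $1+a(x_0)$. For large $K$, Lemma~\ref{lem:fork} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ngca}]
Take $M$ from Proposition~\ref{prop:identity}, take $K$ from Lemma~\ref{lem:two}, and take an integer $B\ge1+\max(B(\cT,1),B(\cT',1))$. Let $g_i$ be the function that Lemma~\ref{lem:two} gives for $a_i$. Let $\sY$ be the following law: draw one random frame $U:\R^{\ell+1}\to\R^d$, and obtain the $i$-th point by planting $1+g_i$ on $U$.

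By Lemma~\ref{lem:two}(i), $\sY=\sX_d(\mathbf p,1)$ for a random sequence $\mathbf p$ of patterns on $\cT'$. Proposition~\ref{prop:decoy} gives $\sY\approx\sG_d$.

We can also generate $\sY$ in another way. Independently for each $i$, draw $z_i$ with density $(1+a_i)\phi_1$, and then draw a pattern $p_i$ on $\cT$ from the mixture in Lemma~\ref{lem:two}(ii) at $x_0=z_i$. These draws are advice. Let $(y_1,\dots,y_N)\sim\sX_{d-1}(\mathbf p,1)$. Draw a Haar orthogonal $d\times d$ matrix $(v\mid W)$, and output the points
\[z_iv+Wy_i,\qquad i=1,\dots,N.\]
If $U'$ is the frame used in $\sX_{d-1}(\mathbf p,1)$, then $(v\mid WU')$ is a random frame, and the $i$-th point has $1+g_i$ planted on it. So the output has law $\sY$. If instead $(y_1,\dots,y_N)\sim\sG_{d-1}$, the output has law $\sH_d(\mathbf a)$. Applying this map to the chain from Proposition~\ref{prop:decoy} gives $\sY\approx\sH_d(\mathbf a)$. Joining the two chains proves the theorem.
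\end{proof}

\section{Lower Bounds for Robust Estimation}\label{sec:robust}

In this section $M$ and $K$ are fixed, and implied constants may depend on them.

\subsection{The Univariate Distributions}

To first order, shifting the mean of $\cN(0,1)$ perturbs its density by a multiple of $\He_1\phi_1$, and changing the variance perturbs it by a multiple of $\He_2\phi_1$. We cancel the low moments of these perturbations at a small cost in $L^1$.

\begin{lemma}\label{lem:univariate}
Let $j\in\{1,2\}$. There is a constant $C$ such that, for every $R\ge1$, some real function $a$ satisfies $\E[a(Z)Z^i]=0$ for $0\le i<M$, and
\[\E|a-\He_j|\le CR^{-j},\qquad \|a\|_K\le e^{CR^2}.\]
\end{lemma}

\begin{proof}
Let $f(z)=R\sin(z/R)$ if $j=1$, and let $f(z)=2R^2(1-\cos(z/R))-1$ if $j=2$. Then $|f(z)-\He_j(z)|\le|z|^{j+2}/R^2$ and $\|f\|_K=O(R^2)$. So for a fixed polynomial $P$ we have $\E[fP]=O(1)$, and $\E[fP]=O(R^{-2})$ if $\deg P<j$.

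The density of $\cN(u,1/2)$ relative to $\cN(0,1)$ is
\[\psi_u(z)=\sqrt2\,e^{u^2}e^{-(z-2u)^2/2}.\]
Since $e^{-(z-2u)^2/2}=\E\,e^{\ii Z(z-2u)}$, we have $\|\psi_u\|_K=O(e^{u^2})$. Let $(\Gamma P)(u)=\E[\psi_uP]=\E P(u+Z/\sqrt2)$. The map $\Gamma$ is a degree-preserving bijection on polynomials. Let $L_l(z)=\sum_{i<M}L_{l,i}z^i$, for $0\le l<M$, be the Lagrange polynomials for the nodes $0,\dots,M-1$. Put
\[w_l=\sum_{i<M}L_{l,i}\,R^{-i}\,\E\big[f\cdot\Gamma^{-1}(z^i)\big]\qquad\text{and}\qquad a=f-\sum_{l<M}w_l\psi_{lR}.\]
In $w_l$, the terms with $i<j$ are $O(R^{-2})$ and the others are $O(R^{-j})$. So $w_l=O(R^{-j})$, and both bounds follow.

If $\deg P<M$, then $(\Gamma P)(z)=\sum_l(\Gamma P)(lR)\,L_l(z/R)$. Applying $\Gamma^{-1}$ and integrating against $f$ gives $\E[fP]=\sum_lw_l\,\E[\psi_{lR}P]$. Hence $\E[aP]=0$.
\end{proof}

Given a small $\eps$, we apply the lemma with
\begin{equation}\label{eq:parameters}
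R=\sqrt{\frac{\log(1/\eps)}{4C}},\qquad\text{and we set}\qquad\delta=\frac{\eps R^j}{10C}.
\end{equation}
Then $\|a\|_K\le\eps^{-1/4}$, so $\delta R\|a\|_K\to0$ as $\eps\to0$. Thus for small $\eps$,
\begin{equation}\label{eq:admissible}
\lambda a\text{ is $(M,K)$-admissible for all real $\lambda$ with }|\lambda|\le\delta R.
\end{equation}
Let $D_1=\cN(\delta,1)$ and $D_2=\cN(0,1+2\delta)$. By Taylor's theorem, the density of $D_j$ is within $O(\delta^2)$ of $(1+\delta\He_j)\phi_1$ in $L^1$. So for small $\eps$,
\begin{equation}\label{eq:tv}
d_{\mathrm{TV}}\big((1+\delta a)\phi_1,\,D_j\big)\le\tfrac12\delta CR^{-j}+O(\delta^2)\le\eps/10.
\end{equation}

\begin{lemma}\label{lem:coupling}
Suppose that an estimator succeeds with probability at least $2/3$ on $\eps$-corrupted samples from $D$, and that $d_{\mathrm{TV}}(D,D')\le\eps/10$. Then on independent samples from $D'$, it meets its guarantee for $D$ with probability at least $17/30$.
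\end{lemma}

\begin{proof}
Couple the two samples point by point. By Markov's inequality, more than $\eps N$ points differ with probability at most $1/10$. Consider the adversary that substitutes the coupled sample whenever its budget allows. The estimator's input then equals the sample from $D'$ except with probability $1/10$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mean}}

It suffices to treat $\gamma=1$. Indeed, every large $k$ equals $\lceil d^\gamma\rceil$ for some $d\le k^{1/\gamma}$. Appending $d-k$ independent standard Gaussian coordinates to each point turns an instance in dimension $k$ into a $k$-sparse instance in dimension $d$. This only multiplies the exponent $t$ by $O(1/\gamma)$.

Take $M,K$ from Theorem~\ref{thm:ngca-informal}, with $t$ replaced by a large absolute multiple of $t$ to allow for the test below. Use~\eqref{eq:parameters} with $j=1$, and define $\kappa$ by $\kappa\,\eps\sqrt{\log(1/\eps)}=\delta/3$. This $\kappa$ does not depend on $\eps$. Given an estimator with error $\delta/3$, run it and accept if $\|\widehat\mu\|_2\ge\delta/2$.

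On samples from $\cN(0,I)$, this test accepts with probability at most $1/3$. By~\eqref{eq:tv}, the density $(1+\delta a(v\cdot x))\phi_d(x)$ is within total variation $\eps/10$ of $\cN(\delta v,I)$. On samples from this density, the test accepts with probability at least $17/30$, by Lemma~\ref{lem:coupling}. Its advantage is therefore at least $7/30$. Since $\delta a$ is admissible, this contradicts Theorem~\ref{thm:ngca-informal}.\qed

\subsection{Proof of Theorem~\ref{thm:pca}}

As before, we test in dimension $k=\lceil d^\gamma\rceil$, append Gaussian coordinates to all samples, and choose $M,K$ for an exponent $O(t/\gamma)$. Use~\eqref{eq:parameters} with $j=2$, and put $\rho=2\delta$, which is a constant multiple of $\eps\log(1/\eps)$. By~\eqref{eq:tv}, the planted distribution is within $\eps/10$ of $\cN(0,I+\rho vv^T)$.

For (i), accept if $\|\widehat\Sigma-I\|_2\ge\rho/2$; it is enough to compute the norm to within $\rho/10$. The advantage is again at least $7/30$.

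For (ii), compute $\widehat v$, and then estimate the mean of $\cos(\widehat v\cdot x)$ on fresh samples. Under $\cN(0,I)$ this mean is $e^{-1/2}$, whatever the unit vector $\widehat v$ is. Under the planted distribution, $(\widehat v\cdot v)^2\ge1/100$ with probability at least $17/30$. In that case the mean is at most
\[e^{-(1+\rho/100)/2}+\eps/5\le e^{-1/2}-\eps\]
for small $\eps$, because $\rho/\eps\to\infty$. So $O(1/\eps^2)$ fresh samples separate the two cases with probability $99/100$. The resulting test has advantage above $1/2$, which contradicts Theorem~\ref{thm:ngca-informal}.\qed

\subsection{Proof of Theorem~\ref{thm:reg}}

Choose the parameters as in the proof of Theorem~\ref{thm:mean}, and let $\bar y$ denote $y$ clipped to $[-R,R]$. Draw $y\sim\cN(0,1)$, and then draw $x$ with density $(1+\delta\bar y\,a(v\cdot x))\phi_d(x)$.

The regression model with $w=\delta v$ has density within $O(\delta^2)$ of $(1+\delta y\,(v\cdot x))\phi_d(x)\phi_1(y)$ in $L^1$. Its total variation distance from our distribution is therefore at most
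\[\tfrac12\delta\big(C/R+\E|y-\bar y|\big)+O(\delta^2)\le\eps/10\]
for small $\eps$, since $\E|y-\bar y|\le e^{-R^2/2}$. As in the proof of Theorem~\ref{thm:mean}, an estimator with error $\delta/3$ distinguishes our distribution from the model $w=0$ with advantage at least $7/30$.

The labels have the same law in both cases and are independent of $v$. So we can fix labels $y_1,\dots,y_N$ that preserve the advantage. This gives a distinguisher between $\sH_d(\mathbf a)$ and $\sG_d$, where $a_i=\delta\bar y_ia$ is admissible by~\eqref{eq:admissible}. Theorem~\ref{thm:ngca} and Lemma~\ref{lem:chain} then contradict Hypothesis~\ref{hyp}.\qed

\section{Conclusion}

If sparse parities with noise are hard, the best polynomial-time errors under adversarial contamination are $\Theta(\eps\sqrt{\log(1/\eps)})$ for the mean of a Gaussian and $\Theta(\eps\log(1/\eps))$ for its covariance, and iterative filtering attains both. More generally, for small smooth perturbations of the Gaussian, moment matching gives hardness against all polynomial-time algorithms.

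The reduction has three limitations. It is nonuniform. It needs a very large number of matched moments for a given exponent $t$, so it does not recover the quantitative tradeoffs known for Statistical Query algorithms. It also reaches sparse problems only by padding, and so leaves open the case $k=d^{o(1)}$.

\begin{thebibliography}{DKKLMS16}
\small
\bibitem[AM69]{AM69} M.~F. Atiyah and I.~G. Macdonald. \emph{Introduction to Commutative Algebra}. Addison-Wesley, 1969.
\bibitem[BB20]{BB20} M. Brennan and G. Bresler. Reducibility and statistical-computational gaps from secret leakage. In \emph{COLT}, 2020.
\bibitem[BBHLS21]{BBHLS21} M. Brennan, G. Bresler, S.~B. Hopkins, J. Li, and T. Schramm. Statistical query algorithms and low-degree tests are almost equivalent. In \emph{COLT}, 2021.
\bibitem[BDLS17]{BDLS17} S. Balakrishnan, S.~S. Du, J. Li, and A. Singh. Computationally efficient robust sparse estimation in high dimensions. In \emph{COLT}, 2017.
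\bibitem[BP21]{BP21} A. Bakshi and A. Prasad. Robust linear regression: Optimal rates in polynomial time. In \emph{STOC}, 2021.
\bibitem[BRST21]{BRST21} J. Bruna, O. Regev, M.~J. Song, and Y. Tang. Continuous LWE. In \emph{STOC}, 2021.
\bibitem[DKKLMS16]{DKKLMS16} I. Diakonikolas, G. Kamath, D.~M. Kane, J. Li, A. Moitra, and A. Stewart. Robust estimators in high dimensions without the computational intractability. In \emph{FOCS}, 2016.
\bibitem[DKKPS19]{DKKPS19} I. Diakonikolas, S. Karmalkar, D. Kane, E. Price, and A. Stewart. Outlier-robust high-dimensional sparse estimation via iterative filtering. In \emph{NeurIPS}, 2019.
\bibitem[DKPP24]{DKPP24} I. Diakonikolas, S. Karmalkar, S. Pang, and A. Potechin. Sum-of-squares lower bounds for non-Gaussian component analysis. In \emph{FOCS}, 2024.
\bibitem[DKS17]{DKS17} I. Diakonikolas, D.~M. Kane, and A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. In \emph{FOCS}, 2017. arXiv:1611.03473.
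\bibitem[DKS19]{DKS19} I. Diakonikolas, W. Kong, and A. Stewart. Efficient algorithms and lower bounds for robust linear regression. In \emph{SODA}, 2019.
\bibitem[FGKP09]{FGKP09} V. Feldman, P. Gopalan, S. Khot, and A.~K. Ponnuswami. On agnostic learning of parities, monomials, and halfspaces. \emph{SIAM J. Comput.}, 39(2), 2009.
\bibitem[GVV22]{GVV22} A. Gupte, N. Vafa, and V. Vaikuntanathan. Continuous LWE is as hard as LWE \& applications to learning Gaussian mixtures. In \emph{FOCS}, 2022.
\bibitem[HL19]{HL19} S.~B. Hopkins and J. Li. How hard is robust mean estimation? In \emph{COLT}, 2019.
\bibitem[KK14]{KK14} A. Klivans and P. Kothari. Embedding hard learning problems into Gaussian space. In \emph{APPROX/RANDOM}, 2014.
\bibitem[LRV16]{LRV16} K.~A. Lai, A.~B. Rao, and S. Vempala. Agnostic estimation of mean and covariance. In \emph{FOCS}, 2016.
\bibitem[Val15]{Val15} G. Valiant. Finding correlations in subquadratic time, with applications to learning parities and the closest pair problem. \emph{J. ACM}, 62(2), 2015.
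\bibitem[Var26]{Var26} G. Vardi. Hardness of learning juntas and decision trees from subexponential LWE. arXiv:2611.41514, 2026.
\bibitem[Whi57]{Whi57} H. Whitney. On functions with bounded $n$th differences. \emph{J. Math. Pures Appl.}, 36, 1957.
\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:search}}\label{app:search}

Give each $j\in[n]$ a uniformly random color $c(j)\in[m]$. With probability $m!/m^m$, the elements of $S^*$ receive distinct colors. Assume for now that they do.

Turn an example $(x,y)$ into an array as follows. Put $x_j$ in position $(c(j),j)$, fill the other positions with fresh random signs, and multiply the first row by $y$. Exactly one element of $S^*$ lies in each row, so the array has relative density $1+\beta\prod_{j\in S^*}b_{c(j),j}$. Do this for $N$ examples, and permute each row by a random permutation shared by the $N$ arrays. The result has law $\sP_1$.

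Now repeat the construction after replacing coordinate $j$ of every example by a fresh random sign. If $j\notin S^*$, the result is still $\sP_1$. If $j\in S^*$, the label becomes independent of the example, and the result is $\sP_0$. Hard-wire approximations to the two acceptance probabilities of the distinguisher. Then $O(\zeta^{-2}\log n)$ independent runs for each $j$ determine $S^*$ with probability $99/100$.

Finally, try $O(e^m)$ colorings. Test each resulting candidate $S$ by estimating $\E[y\prod_{j\in S}x_j]$, which equals $\beta$ if $S=S^*$ and zero otherwise.\qed

\section{Proof of Lemma~\ref{lem:atoms}}\label{app:whitney}

Write $\Delta_\theta^Mf(\xi)=\sum_{l=0}^M(-1)^{M-l}\binom Ml f(\xi+l\theta)$. Let $\Omega$ be the compact set of pairs $(\xi,\theta)$ with $\xi,\theta\ge0$ and $\xi+M\theta\le M$. Note that $\theta\le1$ on $\Omega$.

\begin{fact}[Whitney~\cite{Whi57}]\label{fact:whitney}
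There is a constant $W_M$ such that, for every continuous $f$ on $[0,M]$, some polynomial $P$ of degree less than $M$ satisfies $\max_{[0,M]}|f-P|\le W_M\max_{(\xi,\theta)\in\Omega}|\Delta_\theta^Mf(\xi)|$.
\end{fact}

The complex case follows from the real case by doubling the constant. Implied constants below depend on $M$ and $C$.

For $z\in\R$, let $f_z(\omega)=e^{\omega^2/2+\ii\omega z}$. Then $a_{\xi,\theta}(z)=\Delta_\theta^Mf_z(\xi)$. If $a(z)=\int e^{\ii\omega z}d\alpha(\omega)$, put $d\sigma=e^{-\omega^2/2}d\alpha$, so that $a(z)=\int f_z\,d\sigma$. Since $\E[f_Z(\omega)\He_j(Z)]=(\ii\omega)^j$, the moment conditions say that $\sigma$ annihilates polynomials of degree less than $M$.

\paragraph{Moving the mass to $[0,M]$:}
We claim that for every $\omega$ there are a measure $\pi_\omega$ on $[0,M]$, finitely many coefficients $c_{\omega,l}$, and points $\xi_{\omega,l}$ with $|\xi_{\omega,l}|\le|\omega|$, such that for all $f$,
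\begin{equation}\label{eq:move}
f(\omega)=\int f\,d\pi_\omega+\sum_lc_{\omega,l}\,\Delta_1^Mf(\xi_{\omega,l}),\qquad
\|\pi_\omega\|+\sum_l|c_{\omega,l}|=O\big((1+|\omega|)^M\big).
\end{equation}
For $\omega\in[0,M]$, let $\pi_\omega$ be the point mass at $\omega$. For $\omega>M$, write $\omega=\omega_0+L$ with $\omega_0\in[0,1)$ and an integer $L\ge M$. Division by $(X-1)^M$ gives
\[X^L=\sum_{j<M}\binom Lj(X-1)^j+(X-1)^M\sum_{l=0}^{L-M}\binom{L-1-l}{M-1}X^l.\]
Let $X$ act as the unit shift, apply both sides to $f$, and evaluate at $\omega_0$. This gives~\eqref{eq:move} with $0\le\xi_{\omega,l}\le\omega-M$. For $\omega<0$, apply the previous case to the function $f(M-\cdot)$ at the point $M-\omega$. This gives~\eqref{eq:move} with $\omega\le\xi_{\omega,l}\le0$.

Integrating~\eqref{eq:move} against $\sigma$, with $f=f_z$, yields
\[a(z)=\int f_z\,d\sigma_0+\int a_{\xi,1}(z)\,d\nu_1(\xi).\]
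Here $\sigma_0=\int\pi_\omega\,d\sigma(\omega)$ is supported on $[0,M]$ and has total variation $O(\|a\|_{C+1})$, and
\[\int e^{\xi^2/2+C|\xi|}\,d|\nu_1|\le O(1)\int(1+|\omega|)^Me^{\omega^2/2+C|\omega|}\,d|\sigma|=O(\|a\|_{C+1}).\]
All these integrals converge absolutely, since $|a_{\xi,\theta}|=O(e^{\xi^2/2+M|\xi|})$ and $C\ge M$.

\paragraph{Representing $\sigma_0$:}
The differences in~\eqref{eq:move} vanish on polynomials of degree less than $M$, so $\sigma_0$ also annihilates these polynomials. By Fact~\ref{fact:whitney}, every continuous $f$ on $[0,M]$ satisfies
\[\Big|\int f\,d\sigma_0\Big|\le O(\|a\|_{C+1})\max_{(\xi,\theta)\in\Omega}|\Delta^M_\theta f(\xi)|.\]
So $\Delta^Mf\mapsto\int f\,d\sigma_0$ is a well-defined bounded linear functional on a subspace of $C(\Omega)$. By the Hahn--Banach and Riesz representation theorems, it is given by a measure $\nu_0$ on $\Omega$ of total variation $O(\|a\|_{C+1})$. Taking $f=f_z$ gives $\int f_z\,d\sigma_0=\int a_{\xi,\theta}(z)\,d\nu_0$. The lemma follows with $\nu=\nu_0+\nu_1$, where $\nu_1$ is placed on the line $\theta=1$.\qed

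\end{document}
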